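\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[Negative energy and blow-up for gZK]{Breathers and the blow-up of negative energy solutions in Zakharov--Kuznetsov equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $H^1$ solution with negative energy of the focusing generalized Zakharov--Kuznetsov equation on $\R^2$, with integer power $p\ge3$, blows up in finite or infinite time. Nothing is assumed about the size, decay or symmetry of the data. In the $L^2$ critical case $p=3$ this was known only for masses slightly above that of the ground state. The same conclusion holds on the whole unstable side of the potential well. The proof rests on a rigidity theorem for large non-dispersive solutions, which also excludes breathers moving to the right.
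\end{abstract}

\maketitle

\section{Introduction and main results}

We study the two-dimensional member of the KdV family, the generalized Zakharov--Kuznetsov equation (gZK)
\begin{equation}\label{ZK}
\partial_tu+\partial_x(\Delta u+u^p)=0,\qquad t\in\R,\quad z=(x,y)\in\R^2 .
\end{equation}
The unknown $u$ is real and $p\geq2$ is an integer. The flow preserves the mass and the energy
\[
M(u)=\int u^2,\qquad E(u)=\int\Big(\frac12|\nabla u|^2-\frac{u^{p+1}}{p+1}\Big).
\]
It commutes with the scaling $u\mapsto\lambda^{2/(p-1)}u(\lambda^3t,\lambda z)$ and with the reflections $u\mapsto u(-t,-x,y)$ and $u\mapsto u(t,x,-y)$. The power $p=3$ is $L^2$ critical.

Equation \eqref{ZK} is locally well posed in $H^1(\R^2)$, with persistence of regularity and an existence time that depends only on the $H^1$ norm \cite{Fa,LP,FLP,RV}. By a solution we always mean one given by this theory, and $(T_-,T_+)$ is its maximal interval.

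A \emph{solitary wave} is a solution $\phi(x-ct,y)$ with $c>0$ and
\begin{equation}\label{ell}
\Delta\phi-c\phi+\phi^p=0,\qquad \phi\in H^1(\R^2)\setminus\{0\}.
\end{equation}
Let $Q$ be the positive radial solution for $c=1$, and put
\[
S(u)=E(u)+\tfrac12M(u),\qquad N(u)=\int\big(|\nabla u|^2+u^2-u^{p+1}\big).
\]
It is classical that
\begin{equation}\label{neh}
S(Q)=\min\{S(\phi):\ \phi\ne0,\ N(\phi)=0\}>0 .
\end{equation}
A \emph{breather} is a nonzero global solution, other than a solitary wave, such that
\begin{equation}\label{per}
u(t+\omega,z+z_0)=u(t,z)\quad\text{for some }\omega>0,\ z_0=(x_0,y_0).
\end{equation}

Mu\~noz and Ponce \cite{MP} used two virial identities to exclude standing breathers of the generalized KdV equation for many nonlinearities. Local decay results in this spirit for the Zakharov--Kuznetsov equation appear in \cite{MMPP}. These arguments say little about structures that travel to the right, as solitary waves do.

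Such structures are the main obstacle in the blow-up problem. A negative energy solution that stays bounded in $H^1$ produces in the limit a non-dispersive solution moving to the right, and one has to show that the latter cannot exist. Martel and Merle \cite{MM} classified non-dispersive solutions of the critical KdV equation near the soliton. Merle \cite{Me} deduced blow-up for negative energy when the mass is slightly above that of the soliton. Farah, Holmer, Roudenko and Yang \cite{FHRY} obtained the corresponding theorem for \eqref{ZK} with $p=3$, using a numerically verified spectral property. The finer results in \cite{BGMY,CLY,IP} also concern solutions near $Q$. For larger data there is numerical evidence \cite{KRS}.

Our main result removes the restriction on the size.

\begin{thm}[Blow-up]\label{T1}
Let $p\ge3$ and $u_0\in H^1(\R^2)$. Assume that
\begin{equation}\label{hyp}
E(u_0)<0,\qquad\text{or that}\qquad S(u_0)<S(Q)\ \text{ and }\ N(u_0)<0 .
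\end{equation}
Then the solution with data $u_0$ satisfies
\[
\limsup_{t\to T_+}\|\nabla u(t)\|_{L^2}=\limsup_{t\to T_-}\|\nabla u(t)\|_{L^2}=\infty .
\]
\end{thm}

\begin{rem}
We have $S=\frac{p-1}{2(p+1)}\|u\|_{H^1}^2+\frac1{p+1}N$, and by \eqref{neh} the sign of $N$ is preserved below the level $S(Q)$. So solutions with $S<S(Q)$ and $N\geq0$ are global and bounded; compare \cite{FLP}. Theorem \ref{T1} completes the dichotomy: below the ground state, a solution is global and bounded if and only if $N(u_0)\ge0$. The strict inequalities in \eqref{hyp} cannot be relaxed, because of $Q$ itself.
\end{rem}

\begin{rem}
The theorem applies to $(1+\ve)Q$ for all $\ve>0$ and $p\geq3$. This strengthens the orbital instability of $Q$ (see \cite{FHR} for $p>3$) to instability by blow-up in finite or infinite time. When $p=3$, every solution $\phi$ of \eqref{ell} has zero energy, so the theorem applies to $(1+\ve)\phi$. Thus all solitary waves of the critical equation, including those that change sign, are unstable in this sense.
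\end{rem}

We call a nonzero global solution \emph{non-dispersive} if it is bounded in $H^1$ and there is a path $z(t)=(x(t),y(t))$ such that $\{u(t,\cdot+z(t)):t\in\R\}$ is precompact in $L^2$. We say that it \emph{moves to the right} if, for some $\kappa,C>0$,
\begin{equation}\label{right}
x(t)-x(s)\ge\kappa(t-s)-C\qquad\text{for all }t\ge s .
\end{equation}

\begin{thm}[Rigidity]\label{T2}
Let $p\ge2$, and let $u$ be a non-dispersive solution that moves to the right. Then there are $t_n\in\R$, $z_n\in\R^2$ and a solution $\phi$ of \eqref{ell}, for some $c>0$, such that $u(t_n,\cdot+z_n)\to\phi$ in $H^1$.
\end{thm}

Earlier Liouville theorems for \eqref{ZK} \cite{CMPS,FHRY} assume closeness to the ground state. Here there is no such assumption, and no spectral information on a linearized operator is used.

\begin{thm}[Nonexistence of breathers]\label{T3}
For $p\ge2$, equation \eqref{ZK} has no breather with $x_0>0$. For $p\ge3$ it has no breather with $E\le0$.
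\end{thm}

\begin{rem}
We do not decide whether the blow-up time in Theorem \ref{T1} is finite. Nor do we obtain the analogue of Theorem \ref{T1} for the generalized KdV equation. The second dimension is essential to our proof. Indeed, the modified KdV equation has breathers moving to the right, so Theorems \ref{T2} and \ref{T3} fail on the line.
\end{rem}

We describe the proof of Theorem \ref{T2}. The solution decays exponentially, so its Fourier transform is holomorphic in a tube. In a frame that moves with the mean velocity, the only obstructions to enlarging the tube lie on the complex level curves of the dispersion relation. There is no obstruction at real points. In two dimensions the level curves are connected, and this absence propagates along them. The only exception is one conic, which carries the tail of a solitary wave. An ergodic argument shows that the singularity on this conic is independent of time. The time derivative of the solution then decays faster than any exponential in one direction, and therefore vanishes.

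Several ingredients are borrowed. The exponential decay follows the monotonicity method of \cite{MM,LM}, with the oblique weights of \cite{CMPS}. Improving decay until unique continuation applies is the scheme of Froese and Herbst \cite{FH}. The use of an irreducible level set in that scheme goes back to work on embedded eigenvalues, such as \cite{KV}. Lemma \ref{Har} is a form of Hartogs' lemma; see \cite{HT} for propagation along complex curves. The symmetric coordinates come from \cite{GH}, the zero counting in Step 4 is similar to an argument in \cite{BBG}, and Step 5 is inspired by \cite{KPV}.

In Section 2 we deduce Theorems \ref{T1} and \ref{T3} from Theorem \ref{T2}. Section 3 proves Theorem \ref{T2} in five steps.

\section{Proof of Theorems \ref{T1} and \ref{T3}}

For a smooth weight $\psi(t,z)$, bounded together with its derivatives, solutions satisfy Kato's identity
\begin{equation}\label{Kato}
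\frac d{dt}\int\psi u^2=-\int\big(\psi_x(3u_x^2+u_y^2)+2\psi_yu_xu_y\big)+\int(\psi_t+\Delta\psi_x)u^2+\frac{2p}{p+1}\int\psi_xu^{p+1}.
\end{equation}
It is obtained by integration by parts for smooth solutions, and by approximation in $H^1$ in general. Set
\[
J(u)=\int\Big(3u_x^2+u_y^2-\frac{2p}{p+1}u^{p+1}\Big).
\]

\begin{lem}\label{move}
If $u$ is non-dispersive, then $|z(t)-z(s)|\le C(1+|t-s|)$. If moreover $J(u(t))\le-\kappa_0<0$ for all $t$, then $u$ moves to the right.
\end{lem}

\begin{proof}
Since $\partial_tu$ is bounded in $H^{-2}$, the map $t\mapsto u(t)\in L^2$ is uniformly continuous. All but a small part of the mass of $u(t)$ lies in a ball of fixed radius about $z(t)$. Hence $|z(t)-z(s)|\le C$ when $|t-s|$ is small, and the first claim follows.

Let $\chi$ be smooth, with $\chi'$ compactly supported, $0\le\chi'\le1$, and $\chi(x)=x$ on $[-1,1]$. Fix $s$ and take $\psi=R\chi((x-x(s))/R)$. There is $\theta>0$ such that $|x(t)-x(s)|\le R/2$ for $s\le t\le s+\theta R$ and $R$ large. By interpolation, the orbit is precompact in $L^{p+1}$ as well. So on this time interval, as $R\to\infty$ and uniformly in $s$,
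\[
\frac d{dt}\int\psi u^2\ge-J(u)-o(1),\qquad\int\psi u^2(t)=M(u)\,(x(t)-x(s))+o(R).
\]
For a fixed large $R$ we get $x(s+\theta R)-x(s)\ge\kappa_0\theta R/(2M(u))$ for all $s$. This gives \eqref{right}.
\end{proof}

\begin{lem}\label{var}
Let $p\geq3$.
\begin{enumerate}
\item If $S(\phi)<S(Q)$ and $N(\phi)<0$, then $J(\phi)<-M(\phi)$.
\item Every solution of \eqref{ell}, for any $c>0$, satisfies $S(\phi)\ge S(Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Note that $\int\phi^{p+1}>0$. For $\phi_\lambda=\lambda\phi(\lambda x,y)$ we have
\[
2\frac d{d\lambda}S(\phi_\lambda)=3\lambda^2\int\phi_x^2+\int(\phi_y^2+\phi^2)-\frac{2p}{p+1}\lambda^{p-1}\int\phi^{p+1}.
\]
Divided by $\lambda^2$, this is a decreasing function of $\lambda$, equal to $J(\phi)+M(\phi)$ at $\lambda=1$. If $J(\phi)+M(\phi)\geq0$, then $S(\phi_\lambda)\le S(\phi)<S(Q)$ for $0<\lambda\le1$. But $N(\phi_\lambda)$ is positive for small $\lambda$ and negative at $\lambda=1$. This contradicts \eqref{neh}.

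(2) Let $\sigma=2/(p-1)\in(0,1]$ and $D=\|\nabla\phi\|_{L^2}^2$. The Pohozaev identities give $cM(\phi)=\sigma D$ and $E(\phi)+\frac c2M(\phi)=\frac12D$. Rescaling $\phi$ to speed one and using \eqref{neh}, we find $\frac12D\ge c^\sigma S(Q)$. By the inequality of arithmetic and geometric means,
\[
S(\phi)=\tfrac12D\,(1-\sigma+\sigma c^{-1})\ge\tfrac12D\,c^{-\sigma}\ge S(Q).\qedhere
\]
\end{proof}

We need two standard facts about weak convergence in $H^1(\R^2)$.

\smallskip
\noindent(W1) \emph{Let $u_n$ be solutions, uniformly bounded in $H^1$ on a compact interval $I\ni0$, with $u_n(0)\rightharpoonup\phi$. Then the solution $v$ with data $\phi$ exists on $I$, and $u_n(t)\rightharpoonup v(t)$ for $t\in I$.}

Indeed, on a short interval the $u_n$ are bounded in the space in which the local theory performs its contraction. That space is defined by mixed Lebesgue norms, which are lower semicontinuous. A subsequence converges in $C_tL^2_{\rm loc}$, so its limit is a solution in the uniqueness class and equals $v$. One then iterates in time.

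\smallskip
\noindent(W2) (Profile decomposition \cite{HK}.) \emph{Every bounded sequence $\phi_n$ has a subsequence, and at most countably many weak limits $\phi^j$ of its translates, such that}
\[
\sum_j\|\phi^j\|_{H^1}^2\le\liminf\|\phi_n\|_{H^1}^2,\qquad\sum_j\int(\phi^j)^{p+1}=\lim\int\phi_n^{p+1}.
\]

\begin{proof}[Proof of Theorem \ref{T1}]
If $E(u_0)<0$, then $S<0$ after rescaling with a large $\lambda$. Moreover,
\begin{equation}\label{SN}
\phi\neq0\ \text{ and }\ S(\phi)\le0\quad\Longrightarrow\quad N(\phi)=2S(\phi)-\frac{p-1}{p+1}\int\phi^{p+1}<0 .
\end{equation}
So it suffices to treat the second case in \eqref{hyp}, and by reflection only positive times. Suppose that $u$ is bounded in $H^1$ on $[0,T_+)$, so that $T_+=\infty$. Let $s_0=\max(S(u_0),0)<S(Q)$ and
\[
\mathcal O=\{\phi\in H^1\setminus\{0\}:\ S(\phi)\le s_0,\ N(\phi)\le0\}.
\]
By \eqref{neh}, $N<0$ on $\mathcal O$, and $\mathcal O$ is invariant under the flow. On $\mathcal O$ we have $\|\phi\|_{H^1}^2\le\int\phi^{p+1}\le C\|\phi\|_{H^1}^{p+1}$, hence $\int\phi^{p+1}\ge c_0>0$. By the Gagliardo--Nirenberg inequality, the mass is bounded below on bounded subsets of $\mathcal O$.

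We claim that every bounded sequence in $\mathcal O$ has a subsequence whose translates converge weakly to an element of $\mathcal O$. The profiles in (W2) are not all zero, and they satisfy $\sum S(\phi^j)\le s_0$ and $\sum N(\phi^j)\le0$. If a nonzero profile has $S\le0$, it lies in $\mathcal O$ by \eqref{SN}. Otherwise all profiles have $S\le s_0$, and some nonzero one has $N\le0$. This proves the claim.

Let $\Omega$ be the set of weak limits of sequences $u(t_n,\cdot+z_n)$ with $t_n\to\infty$. It is bounded, weakly closed and invariant under translations. By (W1), its elements generate global solutions that stay in $\Omega$. By the claim, $\Omega\cap\mathcal O$ is not empty. Put
\[
M_*=\inf\{M(\phi):\ \phi\in\Omega\cap\mathcal O\}>0 .
\]
Take a sequence in $\Omega\cap\mathcal O$ whose masses tend to $M_*$. After translation, a subsequence converges weakly to an element of $\Omega\cap\mathcal O$. The limit has mass at least $M_*$, so the convergence is strong in $L^2$.

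Thus the infimum is attained, and the set of minimizers is compact in $L^2$ up to translations. This set is invariant under the flow, so any minimizer generates a non-dispersive solution $v$ with values in $\mathcal O$. By Lemma \ref{var}(1) and Lemma \ref{move}, $v$ moves to the right. Theorem \ref{T2} now gives a solution of \eqref{ell} with $S\le s_0<S(Q)$. This contradicts Lemma \ref{var}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
A nonzero solution satisfying \eqref{per} is non-dispersive with $z(t)=tz_0/\omega$, and its orbit is compact in $H^1$ up to translations. If $x_0>0$, it moves to the right. If $p\ge3$ and $E\le0$, then $\int u^{p+1}>0$ and
\[
J(u)=6E(u)-2\int u_y^2-\frac{2(p-3)}{p+1}\int u^{p+1}\le-2\min_t\int u_y^2<0,
\]
so it moves to the right by Lemma \ref{move}. In both cases Theorem \ref{T2} shows that some $u(t_0)$ solves \eqref{ell}. Hence $u$ is a solitary wave.
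\end{proof}

\section{Proof of Theorem \ref{T2}}

\noindent\underline{Step 1:} Exponential decay and smoothness.

\begin{lem}\label{dec}
There is $a>0$ such that $|\partial_z^\alpha u(t,z)|\le C_\alpha e^{-a|z-z(t)|}$ for all $\alpha$, $t$ and $z$.
\end{lem}

\begin{proof}
By \eqref{right} and Lemma \ref{move}, there is $\theta\in(0,1]$ such that both linear forms $\ell(z)=x\pm\theta y$ satisfy
\[
\ell(z(t)-z(s))\ge\tfrac\kappa2(t-s)-C\qquad(t\ge s).
\]
Let $\Psi(s)=\arctan e^{as}$ with $2a^2\le\kappa/8$, so that $|\Psi'''|\le a^2\Psi'$. Given $t_0$ and $R>0$, use \eqref{Kato} for $t\le t_0$ with
\[
\psi=\Psi\big(\ell(z-z(t_0))-R+\tfrac\kappa4(t_0-t)\big).
\]
Since $3u_x^2+u_y^2\pm2\theta u_xu_y\ge\frac12|\nabla u|^2$, we obtain
\[
\frac d{dt}\int\psi u^2\le-\int\psi_x\Big(\frac12|\nabla u|^2+\frac\kappa8u^2\Big)+2\int\psi_x|u|^{p+1}.
\]
On a unit square $B$, the function $\psi_x$ is comparable to a constant, and
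\[
\int_B|u|^{p+1}\le C\|u\|_{L^{p+1}(B)}^{p-1}\|u\|_{H^1(B)}^2 .
\]
By compactness, the $L^{p+1}(B)$ norm is uniformly small when $B$ is far from $z(t)$. The contribution of those squares is absorbed by the negative term. On the remaining squares, $\psi_x\le Ce^{-aR-a\kappa(t_0-t)/4}$. Also $\int\psi u^2\to0$ as $t\to-\infty$. Integrating in time,
\[
\int_{\ell(z-z(t_0))>R}u^2(t_0)\le Ce^{-aR}.
\]
The solution $u(-t,-x,y)$ also moves to the right, which gives the same bound for $\ell=-x\pm\theta y$. Hence $e^{a|z-z(t)|}u(t)$ is bounded in $L^2$, for a smaller $a>0$.

Let $s_*\ge1$ be the supremum of the $s$ for which $u$ is bounded in $H^s$, and let $0\le s<s_*$. By interpolation and the product rule in Sobolev spaces, $e^{b(x-x(t))}u$ and $e^{b(x-x(t))}u^p$ are bounded in $H^s$ when $|b|$ is small. For $b>0$, conjugating the linear flow by $e^{bx}$ gives a Fourier multiplier of modulus $e^{-bt(3\xi^2+\eta^2-b^2)}$. It maps $H^s$ to $H^{s+r}$ with norm $O(t^{-r/2})$ for $0<t\le1$. Duhamel's formula on $[t-1,t]$, with $r=3/2$ in the nonlinear term, shows that $e^{b(x-x(t))}u$ is bounded in $H^{s+1/2}$.

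For $b<0$ the same holds by reflection. Adding the two bounds and dividing by $\cosh b(x-x(t))$, we find that $u$ is bounded in $H^{s+1/2}$. So $s_*=\infty$, and the lemma follows by interpolation.
\end{proof}

\noindent\underline{Step 2:} The frame of the mean velocity.

\medskip
From now on $z(t)$ is the center of mass of $u(t)$. This changes $z(t)$ by a bounded amount. Let $X$ be the closure of $\{u(t,\cdot+z(t))\}$ in the Schwartz space. It is compact by Lemma \ref{dec}.

Each $\phi\in X$ generates a solution $u_\phi$, with center of mass $z_\phi(t)$, which is a limit of translates of $u$. It satisfies \eqref{right} and Lemma \ref{dec} with the same constants. The formula $T^t\phi=u_\phi(t,\cdot+z_\phi(t))$ defines a continuous flow on $X$. By \eqref{Kato}, $\dot z_\phi(t)$ is a continuous function of $T^t\phi$.

Fix an ergodic invariant probability measure $\mu$ on $X$. By Birkhoff's theorem there is $\mathbf c=(c_x,c_y)$, with $c_x\ge\kappa$, such that
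\[
r(t)=r_\phi(t):=z_\phi(2t)-2t\mathbf c=o(|t|)\qquad(t\to\pm\infty)
\]
for all $\phi$ in an invariant set of full measure. We only consider such $\phi$. The function $r$ is Lipschitz. After a reflection in $y$ we may assume that $c_y\ge0$. We will show that almost every $\phi$ solves \eqref{ell}, which proves the theorem.

Put $U(t,z)=u_\phi(2t,z+2t\mathbf c)$. Let $(h,V)$ be either of the pairs
\[
(U,\,U^{p-1})\qquad\text{and}\qquad(\partial_tU,\,pU^{p-1}),
\]
and let $G=-2\partial_x(Vh)$. The functions $h$, $V$ and their spatial derivatives are $O(e^{-a|z-r(t)|})$. With $\hat h(\zeta)=\int e^{-i\zeta\cdot z}h$ and $\zeta=(\xi,\eta)$, the equation reads
\begin{equation}\label{ode}
\partial_t\hat h=iP\hat h+\hat G,\qquad P=2\xi(\xi^2+\eta^2)+2\,\mathbf c\cdot\zeta .
\end{equation}
We will mostly use the coordinates $\zeta_{1,2}=\xi\pm\eta/\sqrt3$ and the dual coordinates $x_{1,2}=\frac12(x\pm\sqrt3y)$. In them,
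\[
P=P_1(\zeta_1)+P_2(\zeta_2),\qquad P_j(w)=w^3+c_jw,\qquad c_{1,2}=c_x\pm\sqrt3c_y .
\]
Note that $c_1>0$ and $c_1\ge c_2$.

For a smooth function $F(t,z)$, let $\Gamma(F)$ be the interior of the set of $b=(b_1,b_2)\in\R^2$ such that
\[
|e^{b_1x_1+b_2x_2}\partial_z^\alpha F(t,z)|\le C_{\alpha,\ve}e^{\ve|t|}\qquad\text{for all $\alpha$ and all $\ve>0$.}
\]
This set is convex. Since $r(t)=o(|t|)$, the sets $\Gamma(h)$ and $\Gamma(V)$ contain a disc about the origin. Furthermore,
\begin{equation}\label{sum}
\Gamma(G)\supset\Gamma(h)+\Gamma(V),\qquad\Gamma(V)\supset\Gamma(U).
\end{equation}
The transform $\hat F(t,\cdot)$ is holomorphic in the tube $\{\im\zeta\in\Gamma(F)\}$. It is $O(\langle\zeta\rangle^{-n}e^{\ve|t|})$ for all $n$ and $\ve$, uniformly for $\im\zeta$ in a compact subset of $\Gamma(F)$.

Let $\mathcal T=\{\im\zeta\in\Gamma(G)\}$. For $\zeta\in\mathcal T$ with $\pm\im P(\zeta)>0$, define
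\begin{equation}\label{H}
H(\zeta)=\int_{\mp\infty}^0e^{-isP(\zeta)}\hat G(s,\zeta)\,ds .
\end{equation}
This function is holomorphic on $\mathcal T\setminus\{\im P=0\}$. It satisfies
\begin{equation}\label{Hb}
|H(\zeta)|\le C_n\langle\zeta\rangle^{-n}\quad\text{if $|\im P|\ge\delta>0$ and $\im\zeta$ lies in a compact subset of $\Gamma(G)$.}
\end{equation}
By \eqref{ode}, $H=\hat h(0,\cdot)$ where $\im\zeta\in\Gamma(h)$.

We call a point of $\mathcal T$ \emph{regular} if $H$ extends holomorphically to a neighborhood of it, and we denote the extension by $H$ too. All real points are regular, and so are all points where $\im P\neq0$.

\bigskip
\noindent\underline{Step 3:} Continuation along the level curves of $P$.

\begin{lem}\label{Har}
Let $D'\Subset D$ be bounded domains in $\C$, let $D_0\subset D'$ be a disc, and let $\delta>0$. There is $\delta'\in(0,\delta/8)$ with the following property. Let $F(w,\tau)$ be holomorphic on
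\[
\big(D\times\{|\tau|<\delta,\ \im\tau\ne0\}\big)\cup\big(D_0\times\{|\tau|<\delta\}\big).
\]
Suppose that $|F|\le A$ wherever $w\in D_0$ or $|\im\tau|\ge\delta'/2$. Then $F$ extends holomorphically to $D'\times\{|\tau|<2\delta'\}$, and $|F|\le2A$ there.
\end{lem}

\begin{proof}
Expand $F=\sum f_k(w)(\tau-i\delta')^k$. Cauchy's estimates give $|f_k|\le A(\delta'/2)^{-k}$ on $D$ and $|f_k|\le A(\delta/2)^{-k}$ on $D_0$. By the two constants theorem, $|f_k|\le AR^{-k}$ on $D'$, where
\[
R=(\delta/2)^\theta(\delta'/2)^{1-\theta}
\]
and $\theta\in(0,1)$ depends only on the three domains. Choose $\delta'$ so small that $R\ge6\delta'$. Then the series converges for $|\tau-i\delta'|<3\delta'$, with sum at most $2A$. It agrees with $F$ for $w\in D_0$. By the identity theorem in $w$, it agrees with $F$ for all $w\in D'$ when $\im\tau\neq0$.
\end{proof}

Near a point where $\nabla P\ne0$ we can take $P$ as one of the coordinates. The lemma then shows that, in a level curve $\{P=\tau\}$ with $\tau$ real, the regular points form a closed set near that point. They also form an open set. We have proved:

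\smallskip
\noindent(R) \emph{Let $\tau\in\R$, and consider a connected subset of $\mathcal T\cap\{P=\tau\}$ on which $\nabla P\ne0$. If one of its points is regular, then all of them are.}

\begin{lem}\label{gain}
Suppose that $(0,\pm\nu)\in\Gamma(G)$ and that all points of
\[
\Lambda=\{\zeta_1\in\R,\ |\im\zeta_2|\le\nu\}
\]
are regular. Then $(0,s)\in\Gamma(h)$ for $|s|<\nu$. The same holds with the two indices exchanged.
\end{lem}

\begin{proof}
We first show that $H=O(\langle\zeta\rangle^{-n})$ on $\Lambda$ for every $n$. Fix a small $s_0>0$. Where $|\im\zeta_2|\le s_0$, we have $H=\hat h(0,\cdot)$. Where $|\im\zeta_2|\ge s_0$ and $|\re\zeta_2|$ is large, \eqref{Hb} applies, because on $\Lambda$
\begin{equation}\label{imP}
\im P=s(3\rho^2-s^2+c_2),\qquad\zeta_2=\rho+is .
\end{equation}
By continuity, it remains to treat $\zeta_2$ in a bounded rectangle and $|\zeta_1|$ large.

Let $D'\Subset D$ be slightly larger open rectangles, and let $D_0=\{|\zeta_2|<s_0\}$. For real $\tau_0$ with $|\tau_0|$ large, solve $P(\zeta)=\tau_0+\tau$ for $\zeta_1$ near the real cube root of $\tau_0$. The solution is holomorphic in $(\zeta_2,\tau)\in D\times\{|\tau|<1\}$, and $\im\zeta_1\to0$ uniformly as $|\tau_0|\to\infty$. Thus $\im\zeta$ stays in a compact subset of $\Gamma(G)$, and in a compact subset of $\Gamma(h)$ when $\zeta_2\in D_0$. Lemma \ref{Har} applies with $A=C_n|\tau_0|^{-n}$ and with $\delta'$ independent of $\tau_0$. It gives the bound where $|\im P|\le\delta'$. Elsewhere we use \eqref{Hb}.

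Next, the formula
\[
\hat h(t,\zeta)=e^{itP}H(\zeta)+\int_0^te^{i(t-s)P}\hat G(s,\zeta)\,ds
\]
extends $\hat h(t,\cdot)$ to $\Lambda$, holomorphically in $\zeta_2$. Where $|\im P|\le\ve$, it is $O(\langle\zeta\rangle^{-n}e^{3\ve|t|})$. Where $\pm\im P>\ve$, it equals $\int_{\mp\infty}^te^{i(t-s)P}\hat G\,ds$ and obeys the same bound. We shift the contour in the inversion formula to $\im\zeta_2=\pm\nu$, and conclude by convexity.
\end{proof}

By \eqref{sum}, $\Gamma(G)$ contains a neighborhood of $\Gamma(h)$ of fixed width. So Lemma \ref{gain} can be iterated as long as we meet only regular points. By \eqref{imP}, the nonreal points of $\Lambda$ that require attention are those over the hyperbola
\[
\mathcal H=\{\rho+is:\ s^2=3\rho^2+c_2\}.
\]

Suppose that $c_2>0$. Then $\mathcal H$ does not meet the strip $|s|<\sqrt{c_2}$, so $(0,s)\in\Gamma(h)$ for such $s$. In the same way $(s,0)\in\Gamma(h)$ for $|s|<\sqrt{c_1}$. This applies in particular to $h=U$. By convexity and \eqref{sum},
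\begin{equation}\label{rh}
\Gamma(G)\supset\big\{b:\ |b_1|/\sqrt{c_1}+|b_2|/\sqrt{c_2}<2\big\}.
\end{equation}

Still assuming $c_2>0$, we connect the vertices $\pm i\sqrt{c_2}$ of $\mathcal H$ to real points. On the strip $|\im w|\le\sqrt{c_1/3}$ we have $\re P_1'>0$, except at the points $\pm i\sqrt{c_1/3}$. Hence $P_1$ is injective on this strip. On its boundary, $|\im P_1|\ge2(c_1/3)^{3/2}$. So the inverse $P_1^{-1}$ is defined and continuous on $\{|\im w|\le2(c_1/3)^{3/2}\}$, and it is real on the real axis. Since $|P_2(is)|\le2(c_2/3)^{3/2}$ for $|s|\le\sqrt{c_2}$, we can define, for each real $\tau$, the path
\[
\mathcal C_\tau:\qquad\zeta_1=P_1^{-1}\big(\tau-P_2(is)\big),\quad\zeta_2=is,\qquad|s|\le\sqrt{c_2}.
\]
It lies in $\{P=\tau\}$. It lies in $\mathcal T$ by \eqref{rh}, because $1/\sqrt3+1<2$. Its point $s=0$ is real, and at its two ends $\zeta_1$ is real.

Along $\mathcal C_\tau$ we have $P_1'(\zeta_1)\ne0$, unless $c_1=c_2=:c$, $\tau=0$ and $|s|=\sqrt{c/3}$. In that case the path runs along $\{\xi=0\}$ for $|s|\le\sqrt{c/3}$, and it meets the two critical points of $P$ given by
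\[
\zeta^\pm:\qquad(\xi,\eta)=(0,\pm i\sqrt c).
\]

\begin{lem}\label{super}
Assume that $c_1>c_2$, or that $c_1=c_2$ and $\zeta^\pm$ are regular. Then $(0,s)\in\Gamma(h)$ for all $s\in\R$.
\end{lem}

\begin{proof}
Let $(0,\pm\nu)\in\Gamma(G)$. By Lemma \ref{gain} and iteration, it suffices to show that every $\zeta\in\Lambda$ with $\zeta_2\in\mathcal H$ is regular.

Let $\tau=P(\zeta)$, which is real. Move $\zeta_2$ along $\mathcal H$ so that $|\im\zeta_2|$ decreases, and keep $\zeta_1=P_1^{-1}(\tau-P_2(\zeta_2))\in\R$. This path stays in $\Lambda\cap\{P=\tau\}$, and $P_1'(\zeta_1)>0$ on it. If $c_2\le0$, it reaches a real point, and we conclude by (R).

If $c_2>0$, it reaches an end of $\mathcal C_\tau$, so it is enough to know that all points of $\mathcal C_\tau$ are regular. This follows from (R) when $\mathcal C_\tau$ avoids the critical points. Otherwise we apply (R) to each of the three arcs of $\mathcal C_0\setminus\{\zeta^\pm\}$. Each of them contains regular points, because $\zeta^\pm$ are regular.
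\end{proof}

\noindent\underline{Step 4:} The critical points.

\begin{lem}\label{crit}
Let $c_1=c_2=c$. For $\mu$-almost every $\phi$, the points $\zeta^\pm$ are regular for $h=\partial_tU$.
\end{lem}

\begin{proof}
We treat $\zeta^+$; the other point is symmetric. We return to the coordinates $(\xi,\eta)$, in which
\[
P=2\xi q,\qquad q=\xi^2+\eta^2+c .
\]
Let $H_\phi$ and $G_\phi$ denote the functions associated with $h=U$. Integrating by parts in \eqref{H}, we see that the function associated with $h=\partial_tU$ is $iPH_\phi+\hat G_\phi(0,\cdot)$. So we must show that $PH_\phi$ extends holomorphically near $\zeta^+$.

The pair $(\xi,q)$ is a system of coordinates near $\zeta^+$. Consider a small bidisc in these coordinates, contained in the tube over the set in \eqref{rh}. For small real $\tau\ne0$, the level set $\{P=\tau\}$ in the bidisc is an annulus, and it meets $\mathcal C_\tau$. The set $\{\xi=0,\ q\ne0\}$ is a punctured disc, and it meets the middle arc of $\mathcal C_0$. By (R), $H_\phi$ is holomorphic off $\{q=0\}$ in a neighborhood of $\zeta^+$ that does not depend on $\phi$.

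For $\xi$ in a small disc and $t,y\in\C$, define
\[
\Theta_\phi(t,\xi,y)=\oint e^{iy\eta+itP(\xi,\eta)}H_\phi(\xi,\eta)\,d\eta ,
\]
where the contour is a fixed small circle about $i\sqrt c$. This function is holomorphic in $(t,\xi,y)$ and measurable in $\phi$. It satisfies
\begin{equation}\label{Th}
\partial_t\Theta_\phi=2i\xi(\xi^2-\partial_y^2+c)\Theta_\phi .
\end{equation}
For fixed $\xi$, the contour can be shrunk to the zero of $q$, where $P=0$. Hence $\Theta_\phi$ is of exponential type zero in $t$.

Let $s\in\R$ and $\phi'=T^{2s}\phi$, and write $r_\phi(s)=(r^x,r^y)$. Then $U_{\phi'}(t,z)=U_\phi(t+s,z+r_\phi(s))$. By \eqref{H}, the difference $H_{\phi'}-e^{i\zeta\cdot r_\phi(s)+isP}H_\phi$ is holomorphic near $\zeta^+$. Therefore
\begin{equation}\label{coc}
\Theta_{\phi'}(t,\xi,y)=e^{i\xi r^x}\,\Theta_\phi(t+s,\xi,y+r^y).
\end{equation}

We claim that $\partial_t\Theta_\phi\equiv0$ almost surely. By ergodicity we may assume that $\Theta_\phi\not\equiv0$ almost surely. Let $\xi^k\Theta^0_\phi$ be the first nonzero term of its Taylor series in $\xi$. By \eqref{Th}, $\Theta^0_\phi$ depends only on $y$. By \eqref{coc},
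\[
\Theta^0_{\phi'}(y)=\Theta^0_\phi(y+r^y).
\]
Thus $\sup_{y\in\R}|\Theta_\phi^0|\in(0,\infty]$ is almost surely constant. Fix a positive number $\theta$ below it. Since $\im\eta>0$ on the contour, $\Theta^0_\phi(y)\to0$ as $y\to+\infty$. So
\[
Y(\phi)=\max\{y\in\R:\ |\Theta_\phi^0(y)|\ge\theta\}
\]
is well defined, and $Y(\phi')=Y(\phi)-r^y$.

Fix $\xi$ and $y$, and set $R_\phi(t)=\Theta_\phi(t,\xi,y+Y(\phi))$. By \eqref{coc},
\[
R_{\phi'}(t)=e^{i\xi r^x}R_\phi(t+s).
\]
Suppose that, on a set of positive measure, $R_\phi$ has a zero without vanishing identically. Then for some $L$ there is a set of positive measure on which $R_\phi\not\equiv0$ has a zero in $\{|t|<L\}$. By Birkhoff's theorem, for typical $\phi$ the times $s>0$ that lie within distance $L$ of a zero of $R_\phi$ have positive lower density. The number of zeros of $R_\phi$ in $\{|t|<T\}$ then grows at least linearly in $T$. By Jensen's formula, this is impossible for a nonzero entire function of exponential type zero.

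So, almost surely, $R_\phi$ is identically zero or has no zeros. Being of type zero, it is constant in either case. Letting $(\xi,y)$ run through a countable dense set proves the claim.

The claim gives $\oint e^{iy\eta}PH_\phi\,d\eta=0$ for all $y$ and all small $\xi$. Hence $PH_\phi(\xi,\cdot)$ has no singular part inside the contour, and it coincides there with its Cauchy integral. That integral is holomorphic in $(\xi,\eta)$ near $\zeta^+$.
\end{proof}

\noindent\underline{Step 5:} Unique continuation and end of the proof.

\begin{lem}\label{uc}
If $(0,\lambda)\in\Gamma(h)$ for all $\lambda>0$, then $h\equiv0$.
\end{lem}

\begin{proof}
Let $\lambda$ be large and $g=e^{\lambda x_2}h$. Then $\|g(t)\|_{L^2}=O(e^{\ve|t|})$ for every $\ve>0$. For real frequencies $(\zeta_1,\rho)$,
\begin{equation}\label{g}
\partial_t\hat g=i\big(P_1(\zeta_1)+P_2(\rho+i\lambda)\big)\hat g-i(\zeta_1+\rho+i\lambda)\widehat{Vg}.
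\end{equation}
Put $m(\rho)=\im P_2(\rho+i\lambda)=\lambda(3\rho^2-\lambda^2+c_2)$. Let $r_1,r_2$ be the components of $r$ in the coordinates $x_1,x_2$, and set
\[
w_t=\langle x_1-r_1(t)\rangle^{-1}\langle x_2-r_2(t)\rangle^{-1},\qquad A(t)=\|w_tg(t)\|_{L^2}.
\]
Since $|V(t)|\le Cw_t^2$, we have $\|w_t^{-1}Vg(t)\|_{L^2}\le CA(t)$.

For $|\ve|\le1$, $\delta\ge0$ and $\tau\neq0$, let $K(\tau)$ be the Fourier multiplier with symbol
\[
(\zeta_1+\rho+i\lambda)\,e^{i\tau P_1(\zeta_1)}\,e^{i\tau P_2(\rho+i\lambda)-\ve\tau}\,\mathbf 1_{\{(m(\rho)+\ve)\operatorname{sgn}\tau>\delta\}} .
\]
We claim that, uniformly in $\ve$ and $\delta$,
\begin{equation}\label{k}
\|w_tK(t-s)w_s\|_{L^2\to L^2}\le k(t-s),\qquad\int_\R k\le C\lambda^{-1/2}.
\end{equation}
The operator is a sum of two tensor products. We estimate the one-dimensional factors, each placed between its two weights, with $\tau=t-s$.

In $x_1$, the multiplier $e^{i\tau P_1}$ is unitary, and its kernel is a rescaled Airy function of size $O(|\tau|^{-1/3})$. So its norm is $O(\min(1,|\tau|^{-1/3}))$. The kernel of $\zeta_1e^{i\tau P_1}$ is bounded by
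\[
C|\tau|^{-2/3}\big\langle|\tau|^{-1/3}(x_1-x_1'+c_1\tau)\big\rangle^{1/4}.
\]
As $r$ is Lipschitz, $|x_1-x_1'+c_1\tau|\le|x_1-r_1(t)|+|x_1'-r_1(s)|+C|\tau|$. The weighted Hilbert--Schmidt norm is therefore $O(|\tau|^{-3/4}+|\tau|^{-1/2})$.

In $x_2$, the norm of a multiplier is at most a constant times the smaller of the $L^\infty$ and $L^1$ norms of its symbol. Write $m+\ve=3\lambda(\rho^2-\rho_0^2)$, with $\rho_0$ comparable to $\lambda$. Our two symbols are bounded by $|\rho+i\lambda|^je^{-3\lambda|\tau||\rho^2-\rho_0^2|}$, for $j=0,1$. This gives the respective bounds
\[
C\min\Big(1,\frac1{\lambda^2|\tau|}\Big)\qquad\text{and}\qquad C\min\Big(\lambda+(\lambda|\tau|)^{-1/2},\frac1{\lambda|\tau|}\Big).
\]
Multiply the factors and integrate separately over $|\tau|<\lambda^{-2}$ and $|\tau|>\lambda^{-2}$. The two products contribute $O(\lambda^{-1/2})$ and $O(\lambda^{-1}\log\lambda)$. This proves \eqref{k}.

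We now show that $A$ is bounded. Let $0<\ve\le1$ and $t\ge0$, and consider the equation for $e^{-\ve t}g$ obtained from \eqref{g}. This function decays exponentially in $L^2$ as $t\to+\infty$. We integrate the frequencies with $m+\ve>0$ from time $0$, and the others from $+\infty$. By \eqref{k} with $\delta=0$, for $\lambda$ large independently of $\ve$,
\[
\sup_{t\ge0}e^{-\ve t}A(t)\le\|g(0)\|_{L^2}+\frac12\sup_{t\ge0}e^{-\ve t}A(t).
\]
The supremum is finite. Letting $\ve\to0$, we get $A(t)\le2\|g(0)\|_{L^2}$ for $t\ge0$. Negative times are treated in the same way, with $\ve<0$.

Finally, take $\ve=0$ and $\delta>0$. We integrate \eqref{g} from $-\infty$ where $m>\delta$, and from $+\infty$ where $m<-\delta$. No boundary terms appear, since $g$ grows subexponentially. With $\Pi_\delta$ the Fourier projection onto $\{|m|>\delta\}$, estimate \eqref{k} gives
\[
\|w_t\Pi_\delta g(t)\|_{L^2}\le\frac12\sup_\R A .
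\]
As $\delta\to0$, $\Pi_\delta g(t)\to g(t)$ in $L^2$. Hence $\sup A\le\frac12\sup A$, and $g\equiv0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T2}]
Suppose that $c_y>0$. Then $c_1>c_2$, and Lemmas \ref{super} and \ref{uc} with $h=U$ give $U\equiv0$. This is impossible, since $M(\phi)=M(u)>0$.

Hence $c_y=0$ and $c_1=c_2=c_x=:c>0$. Lemmas \ref{crit}, \ref{super} and \ref{uc}, with $h=\partial_tU$, give $\partial_tU\equiv0$ for almost every $\phi$. For such $\phi$ we have $u_\phi(t,x,y)=\phi(x-ct,y)$, so that
\[
\partial_x(\Delta\phi-c\phi+\phi^p)=0 .
\]
Since $\phi$ is a nonzero Schwartz function, it solves \eqref{ell}. It belongs to $X$, so it is a limit in $H^1$ of translates of $u(t_n)$ for some sequence $t_n$.
\end{proof}

\end{document}
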